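\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[Gelfond's problem for integers with restricted digits]
{The sum of digits of squares, cubes and fourth powers of integers with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $s_q(n)$ for the sum of the digits of $n$ in base $q$. In 1968, Gelfond
asked for the distribution of $s_q(p(n))$ in residue classes, where $p$ is a
polynomial. For degrees two, three and four, and in every base, we prove
equidistribution with a power saving when the digits of $n$ are confined to an
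arbitrary set with at least two elements. We also prove a local limit theorem
for $s_q(p(n))$ on the integers with $s_q(n)=k$, where $k$ may be far from its
mean, and we deduce lower bounds for the number of solutions of
$s_q(p(n))=r\,s_q(n)$.
\end{abstract}

\maketitle

\section{Introduction}

For $q\geq 2$ we write $s_q(n)$ for the sum of the digits of $n$ in base $q$.
Throughout, $p\in\Z[x]$ is a polynomial of degree $h\geq2$ with $p(n)\geq 0$ for
all $n\geq0$. The third problem of Gelfond~\cite{Ge} asks for the distribution of
$s_q(p(n))$ modulo $m$. C.~Mauduit and J.~Rivat~\cite{MR} solved it for squares,
and M.~Drmota, C.~Mauduit and J.~Rivat~\cite{DMR11} for prime bases that are large
in terms of $p$. L.~Spiegelhofer~\cite{Sp23} settled the case $p(n)=n^3$, $q=m=2$.

A second line of research compares $s_q(p(n))$ with $s_q(n)$. It goes back to
K.~Stolarsky~\cite{St}. G.~Melfi~\cite{Me} and K.~Hare, S.~Laishram and
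T.~Stoll~\cite{HLS} constructed many $n$ with $s_2(n^2)=s_2(n)$, and
J.~Saunders~\cite{Sa} showed that $s_2(n^2)/s_2(n)$ takes every positive rational
value. Melfi's prediction for the number of solutions rests on the hypothesis that
the two digit sums are independent, even when $s_2(n)$ is so far from its mean that
only $N^{\delta}$ integers $n<N$ qualify, with $\delta<1$.

Both lines lead to the same question: how is $s_q(p(n))$ distributed when $n$ runs
through a thin set defined by its own digits? The standard examples of such sets
are the integers with missing digits~\cite{EMS} and those with a fixed sum of
digits~\cite{MS}. For missing digits, $s_q(n)$ itself has been studied in residue
classes (see~\cite{SA}), and B.~Green~\cite{Gr} proved an estimate for Weyl sums.
We know of no earlier equidistribution result for $s_q(p(n))$ on these sets, even
for $p(n)=n^2$. Our purpose is to answer the question for $h\leq4$, however small
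$\delta$ is. As usual $e(x)=e^{2\pi i x}$, and $\|x\|$ is the distance from $x$ to
the nearest integer.

\begin{theo}\label{missing}
Let $h\in\{2,3,4\}$ and let $\cD\subseteq\{0,\dots,q-1\}$ have at least two
elements. Let $\cK(N)$ be the set of positive integers $n<N$ all of whose digits
lie in $\cD$. There is $c>0$ such that for all real $\theta$,
\begin{equation}\label{eq:missing}
 \sum_{n\in\cK(N)}e\bigl(\theta s_q(p(n))\bigr)\ll
 \#\cK(N)\,N^{-c\|(q-1)\theta\|^2}.
\end{equation}
Consequently, for all integers $a$ and $m\geq2$, with $d=\gcd(m,q-1)$,
\begin{multline}\label{eq:classes}
 \#\{n\in\cK(N):\ s_q(p(n))\equiv a \bmod m\}\\
 =\frac dm\,\#\{n\in\cK(N):\ p(n)\equiv a\bmod d\}
 +O\bigl(\#\cK(N)\,N^{-c/m^2}\bigr).
\end{multline}
The constants depend only on $q$ and $p$.
\end{theo}

For example, among the integers written with the decimal digits $0$ and $1$ only,
asymptotically one half have a fourth power with even digit sum. The factor $q-1$
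in~\eqref{eq:missing} and the modulus $d$ in~\eqref{eq:classes} are forced by the
congruence
\begin{equation}\label{nines}
 s_q(n)\equiv n \bmod (q-1).
\end{equation}

The same proof applies to digits with unequal frequencies. Let
$\delta_0,\delta_1,\dots$ be independent, identically distributed random elements of
$\cD$, each element of $\cD$ having probability at least $\varepsilon>0$. Put
\[
 X_{[A,B)}=\sum_{A\leq j<B}\delta_jq^j,\qquad X_L=X_{[0,L)}.
\]
By a \emph{digital weight} we mean a product $\chi=\prod_j\chi_j(\delta_j)$ with
$|\chi_j|\leq1$, such as $e(\xi X_L+\vartheta s_q(X_L))$.

\begin{theo}\label{random}
Let $h\in\{2,3,4\}$. There is $c>0$ such that for all real $\theta$ and all digital
weights $\chi$,
\[
 \E\,\chi\, e\bigl(\theta s_q(p(X_L))\bigr)\ll \exp\bigl(-c\|(q-1)\theta\|^2L\bigr).
\]
The constants depend only on $q$, $p$ and $\varepsilon$.
\end{theo}

Theorems~\ref{missing} and~\ref{random} are proved in Section~\ref{sec:main}.
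We next fix the value of $s_q(n)$. It turns out that, apart from~\eqref{nines}, this
has no asymptotic effect on the local distribution of $s_q(p(n))$. Set
$\mu_q=(q-1)/2$ and $\sigma_q^2=(q^2-1)/12$.

\begin{theo}\label{local}
Let $h\in\{2,3,4\}$ and $\kappa>0$. Uniformly for integers $k$ and $m$ with
$\kappa L\leq k\leq(q-1-\kappa)L$ and $m\equiv p(k)\bmod (q-1)$, we have
\begin{multline*}
 \frac{\#\{n<q^L:\ s_q(n)=k,\ s_q(p(n))=m\}}{\#\{n<q^L:\ s_q(n)=k\}}\\
 =\frac{q-1}{\sqrt{2\pi h\sigma_q^2L}}
 \left(\exp\Bigl(-\frac{(m-h\mu_qL)^2}{2h\sigma_q^2L}\Bigr)+O(L^{-1/5})\right).
\end{multline*}
\end{theo}

This gives many solutions for prescribed ratios of the two digit sums.

\begin{theo}\label{ratio}
Let $h\in\{2,3,4\}$ and let $r>h/2$ be rational. The equation
\begin{equation}\label{eq:ratio}
 s_q(p(n))=r\,s_q(n)
\end{equation}
is solvable if and only if there is an integer $k$ with $rk\in\Z$ and
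$p(k)\equiv rk \bmod (q-1)$. In that case it has $\gg N^{\beta_r}/\log N$ solutions
$n<N$, where
\[
 q^{\beta_r}=\min_{u>0}\ (1+u+\dots+u^{q-1})\,u^{-h\mu_q/r}.
\]
\end{theo}

Thus $s_2(n^2)=3s_2(n)$ and $s_2(n^4)=3s_2(n)$ each have $\gg N^{0.918}$ solutions
below $N$, and $s_2(n^3)=2s_2(n)$ has $\gg N^{0.811}$. Both results are proved in
Section~\ref{sec:local}. Theorem~\ref{local} confirms the independence hypothesis
when $s_q(n)$ deviates from its mean and $s_q(p(n))$ does not. In Melfi's
conjecture on $s_2(n^2)=s_2(n)$ both sums deviate, and we do not prove that
conjecture.

We follow Mauduit and Rivat~\cite{MR} in removing digits of $p(n)$ by differencing.
We follow Spiegelhofer~\cite{Sp20,Sp23} in removing digits that depend linearly on a
variable one block at a time, until a Gowers norm remains. The shifts used in these
papers do not preserve a thin set. One can resample digits of $n$ instead, but
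disjoint groups of digits have too little entropy to remove all the blocks. The main
new step, Proposition~\ref{removal}, splits the same range of positions into $R$
sparse random sets. Their conditional entropies add up to a constant multiple of
$\log R$ times the length of the range, so for large $R$ there is enough. We apply
this to the lowest and to the highest digits of $n$. For $h\geq5$ a positive
proportion of the digits of $p(n)$ is linear in neither, and the method stops there.

\section{Auxiliary results}\label{sec:aux}

The letter $c$ denotes a positive constant that may change from line to line. All
constants may depend on $q$, $p$ and $\varepsilon$. We write $\T=\R/\Z$, and $\cC$
for complex conjugation. For $\omega\in\{0,1\}^R$ let $|\omega|=\sum\omega_r$. For
other vectors, $|\cdot|$ and $\|\cdot\|$ denote the maximum over the coordinates.

We use two standard inequalities. If $\nu$ is a finite positive measure on $\T^d$
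and $B$ is a cube of side $1/H$ with $H\in\Z$, then the Fej\'er kernel gives
\begin{equation}\label{fejer}
 \nu(B)\ll_d H^{-d}\sum_{a\in\Z^d,\ |a|<H}|\widehat\nu(a)|.
\end{equation}
If $Y_1,\dots,Y_d$ are independent, $Y_i'$ are independent copies of them, and
$b_i$ is a function bounded by $1$ that does not depend on $Y_i$, then $d$
applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
 \bigl|\E\,e(\beta Y_1\cdots Y_d)\,b_1\cdots b_d\bigr|^{2^d}
 \leq\E\,e\Bigl(\beta\prod_i(Y_i-Y_i')\Bigr).
\end{equation}

\subsection{Exponential sums}
Let $\Delta$ be the greatest common divisor of the differences of elements of $\cD$,
and put $\varphi_k(\xi)=\E\,e(\xi X_k)$. We have
$|\E\,e(\xi\delta_0)|\leq1-c\|\Delta\xi\|^2$. Hence we can fix $c_0\in(0,1/4]$ with
\begin{equation}\label{c0}
 |\E\,e(\xi\delta_0)|\leq1-2c_0\qquad\text{whenever }\|\Delta\xi\|\geq1/(2q).
\end{equation}
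Call an integer $j$ \emph{large} for $\tau\in\R$ if $\|q^j\tau\|\geq1/(2q)$. Let
$N_j$ be an integer nearest to $q^j\tau$. Then $|N_{j+1}-qN_j|\leq q$, and
$N_{j+1}=qN_j$ unless $j$ is large. So, as $\tau$ runs through the numbers in
$[0,1)$ with at most $v$ large indices in $[0,k)$, the integer $N_k$ takes at most
\begin{equation}\label{count}
 2\sum_{i\leq v}\binom ki(2q+1)^i
\end{equation}
values. This is the Erd\H os--Kahane argument~\cite{Ka}.

\begin{lem}\label{linear}
Let $\kappa>0$, and suppose that $\|j\Delta\beta\|\geq q^{-k}$ for $1\leq j\leq2M$.
Let $\nu$ be a positive measure on $\Z\cap[-M,M]$ of total mass $O(1)$ whose atoms
are $O(e^{-\kappa k})$. Then, with $c$ depending on $\kappa$ and uniformly in $\xi$,
\[
 \int|\varphi_k(\xi+\beta m)|\,d\nu(m)\ll e^{-ck}.
\]
\end{lem}

\begin{proof}
Take $v=c'k$ with $c'$ so small that~\eqref{count} is $O(e^{\kappa k/2})$.
By~\eqref{c0} we have $|\varphi_k(\xi')|\leq(1-2c_0)^v$ unless $\Delta\xi'$ lies in one
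of $O(e^{\kappa k/2})$ arcs of length $q^{-k}$. Each arc contains
$\Delta(\xi+\beta m)$ for at most two values of $m$.
\end{proof}

The next lemma is a simple variant of Green's estimate~\cite{Gr}, and its proof
starts with the same decoupling.

\begin{lem}\label{weyl}
Let $f$ be a real polynomial of degree $d\in\{2,3,4\}$ whose leading coefficient
$\alpha$ satisfies $q^{-dB+M}\leq|\alpha|\leq q^{-dA-M}$, where $M\geq0$. Then for
every digital weight $\chi$,
\[
 \E\,\chi\,e\bigl(f(X_{[A,B)})\bigr)\ll e^{-cM}.
\]
\end{lem}

\begin{proof}
We may assume that $\ell=\lfloor M/100\rfloor$ is large. By hypothesis there is an
integer $u\in[A,B-7\ell]$ such that $\beta=d!\,\alpha\,q^{du+\ell d(d-1)/2}$
satisfies $q^{-d\ell}\leq|\beta|<q^{-d\ell+d}$. Starting at position $u$, take $d-1$
consecutive blocks of $\ell$ digits, followed by one block of $d\ell$ digits. Fix all
other digits. By~\eqref{box}, the $2^d$-th power of the modulus of the average is at
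most
\[
 \E\,|\varphi_{d\ell}(\beta m_1\cdots m_{d-1})|^2,
\]
where the $m_i$ are independent copies of $X_\ell-X_\ell'$. Their atoms are at most
$(1-\varepsilon)^\ell$. We may therefore fix nonzero values of $m_2,\dots,m_{d-1}$
and apply Lemma~\ref{linear} to $m_1$.
\end{proof}

\subsection{Gowers norms}
For $f:\T\to\mathbb C$ and $u\in\T^R$ put
\[
 \partial_uf(\tau)=\prod_{\omega\in\{0,1\}^R}\cC^{|\omega|}f(\tau+\omega\cdot u),
 \qquad \|f\|_{U^R}^{2^R}=\iint\partial_uf(\tau)\,d\tau\,du.
\]
This defines a translation invariant seminorm (see~\cite[Chapter~11]{TV}). If
$|f_\omega|\leq1$ for all $\omega$, then
\begin{equation}\label{gcs}
 \Bigl|\int\prod_{\omega\in\{0,1\}^R} f_\omega(\omega\cdot u)\,du\Bigr|
 \leq\|f_{(1,\dots,1)}\|_{U^R}.
\end{equation}
Indeed, the factors with $\omega_1=0$ do not depend on $u_1$. Cauchy--Schwarz in
$u_2,\dots,u_R$ removes them, and the Gowers--Cauchy--Schwarz inequality bounds what
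is left.

Gowers norms of digital sequences were first estimated by Konieczny~\cite{Ko}. We
need a bound that is uniform in $\theta$. For integers $w\geq1$ and $D$ put
\begin{equation}\label{FD}
 T(\tau)=e\bigl(\theta s_q(\lfloor q^w\{\tau\}\rfloor)\bigr),\qquad
 F_D(\tau)=T(\tau)\,\overline{T(\tau+Dq^{-w})}.
\end{equation}

\begin{lem}\label{gowers}
For every $R\geq1$ there is $c_R\in(0,1]$ such that
\[
 q^{-w}\sum_{D\bmod q^w}\|F_D\|_{U^R}^{2^R}\ll_R\exp\bigl(-c_R\|(q-1)\theta\|^2w\bigr).
\]
\end{lem}

\begin{proof}
Put $R'=R+1$. The left side is an average of $\partial_uT(\tau)$, $u\in\T^{R'}$, in
which the first $w$ digits of $\tau,u_1,\dots,u_{R'}$ are uniform and independent of
one another and of the later digits. Fix $v$ with $q^v>R'$, and cut these $w$
positions into blocks of length $2v+2$. Call a block special if its lower $v$ digits
vanish in all of $\tau,u_1,\dots,u_{R'}$, while its upper $v+2$ digits form the
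integer $1$ in every $u_r$ and one of the integers $q^v-R'$, $q^{v+1}-R'$ in $\tau$.

In the sum $\tau+\omega\cdot u$, a carry into a special block stays in the lower $v$
positions, and no carry leaves the block. Now $s_q(q^{v+1}-j)-s_q(q^v-j)$ equals $q-1$
for $1\leq j\leq R'$ and $0$ for $j=0$. So switching between the two choices for
$\tau$ in one special block multiplies $\partial_uT(\tau)$ by $e(\pm(q-1)\theta)$.
The average is therefore at most $\E\,|\cos\pi(q-1)\theta|^{Z}$, where $Z$ is the
number of special blocks. The blocks are special independently, with a fixed positive
probability, and the lemma follows.
\end{proof}

\subsection{Removing linear factors}
Let $\ell$ be large. For a set of integers $I\subseteq[0,\ell)$ put
\[
 M_I(\xi)=\frac1{\#I}\Bigl|\sum_{j\in I}e(q^j\xi)\Bigr|.
\]
We first show that $M_I(\xi)$ is usually small for the random numbers $\xi$ that we
shall meet.

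\begin{lem}\label{conc}
Fix $\eta\in(0,1)$ and let $\#I\geq\varepsilon\ell/2$. The following hold with $c$
independent of $\eta$.
\begin{enumerate}
\item[(i)] If the random number $\xi$ lies in each arc of length $q^{-2\ell}$ with
probability $O(q^{-2\ell})$, then $\Prob(M_I(\xi)>\eta)\ll e^{-c\eta^2\ell}$.
\item[(ii)] Let $\xi=\xi_0+aq^{-k}X_{[A,B)}$, where $a\in\Z$, $0<|a|\leq q^\ell$ and
$A+4\ell\leq k\leq B$. Let $v(a)$ be the number of $j\in\Z$ that are large for
$\Delta a$. Then $v(a)\geq1$ and
\[
 \Prob\bigl(M_I(\xi)>(1-2c_0)^{v(a)}+\eta/2\bigr)\ll e^{-c\eta^2\ell}.
\]
For fixed $v_0$, only $\ell^{O(1)}$ such $a$ have $v(a)\leq v_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Moving $\xi$ by $q^{-2\ell}$ changes $M_I(\xi)$ by $O(q^{-\ell})$, so we may assume
that $\xi$ is uniform on $\T$. Then $e(q^j\xi)$ has mean zero given $q^{j+1}\xi$
modulo $1$, and Azuma's inequality applies.

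(ii) Put $u_m=\|\Delta aq^{m-k}\|$, and let $\mathcal L$ be the set of $m\in\Z$ with
$u_m\geq1/(2q)$. It has $v(a)$ elements and lies in $[k-2\ell,k)$. For
$m\notin\mathcal L$ we have $u_{m+1}=qu_m$. Thus every nonzero $u_m$ belongs to a
geometric progression that ends at an element of $\mathcal L$. This shows that
$v(a)\geq1$, and that the numbers
\[
 \gamma_m=u_m(1-2c_0)^{\#\{m'\in\mathcal L:\ m'>m\}}
\]
satisfy $\sum_m\gamma_m\ll1$.

Up to a constant factor of modulus one, $e(q^j\xi)$ equals
$\prod_{A\leq l<B}e(aq^{j+l-k}\delta_l)$. For $j\in I$, every element of $\mathcal L$
occurs as $j+l$. By~\eqref{c0}, $|\E\,e(q^j\xi)|\leq(1-2c_0)^{v(a)}$. Reveal the digits
$\delta_l$ in increasing order of $l$. Since
$|e(\tau\delta_l)-\E\,e(\tau\delta_l)|\ll\|\Delta\tau\|$, the conditional expectation of
$\sum_{j\in I}e(q^j\xi)$ changes at step $l$ by $O(\sum_{j\in I}\gamma_{j+l})$. Each of
these bounds is $O(1)$ and their sum is $O(\ell)$, so Azuma's inequality applies
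again. The last assertion is~\eqref{count} for $\tau=\Delta|a|q^{-2\ell}$, with
$2\ell$ in place of $k$.
\end{proof}

We now describe the splitting of the digits. Fix two digits $a'<a''$ in $\cD$, and
put $\Delta'=a''-a'$ and $\lambda=c_0/16$. Given $R$, we generate $U=X_\ell$ as follows.
Independently, each position $j<\ell$ receives
\begin{itemize}
\item the colour $0$ and the digit $a'$, with probability $(1-\lambda)\varepsilon$;
\item the colour $r$ and the digit $a''$, with probability $\lambda\varepsilon/R$ for
each $1\leq r\leq R$;
\item otherwise no colour, and a digit chosen so that $\delta_j$ has the right law.
\end{itemize}
Let $I$ be the set of coloured positions, $S_r$ the set of positions of colour $r$, and
$k_r=\#S_r$. The \emph{background} consists of $I$, the digits outside $I$, and
$k_1,\dots,k_R$. Given the background, $(S_1,\dots,S_R)$ is uniform among the tuples of
disjoint subsets of $I$ of these sizes, and
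\[
 U=U_*+[S_1]+\dots+[S_R],\qquad [S]=\Delta'\sum_{j\in S}q^j,
\]
with $U_*$ fixed. Call the background \emph{typical} if $\#I\geq\varepsilon\ell/2$ and
$\lambda/(2R)\leq k_r/\#I\leq2\lambda/R$ for all $r$. For fixed $R$ this fails with
probability exponentially small in $\ell$.

Given $I$, $\eta$ and a positive integer $H$, call $\alpha\in\R^d$ with $d\leq3$
\emph{regular} if the numbers
\[
 M_I(\Delta'a\cdot\alpha),\qquad a\in\Z^d,\quad 0<|a|\leq2H,
\]
are all at most $1-c_0$, and at most $e^{\sqrt\ell}$ of them exceed $\eta$.

In the rest of this section $C\geq1$ is given, $\eta\in(0,c_0]$ is small in terms of
$C$, the integer $R$ is large in terms of $C$ and $\eta$, and
\begin{equation}\label{Hsize}
 H\leq q^{C\ell/R}.
\end{equation}
We condition on a typical background. Constants may depend on $C$, $\eta$ and $R$.

\begin{lem}\label{hash}
Let $\alpha\in\R^d$ be regular and let $A\subseteq I$ satisfy
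$\#A\geq(1-4\lambda)\#I$. If $S$ is a uniformly random subset of $A$ of size $k=k_r$,
then $[S]\alpha$ lies in any given cube of side $1/H$ in $\T^d$ with probability
$O(H^{-d})$.
\end{lem}

\begin{proof}
Put $n=\#A$ and $m(a)=M_A(\Delta'a\cdot\alpha)$. For $0<|a|<H$ we have
\[
 m(a)\leq\frac{1-c_0+4\lambda}{1-4\lambda}\leq1-\frac{c_0}2 .
\]
We count the $a$ with $m(a)>2\sqrt\eta$ by the method of Hal\'asz and Montgomery. Let
$a_1,\dots,a_K$ be distinct such vectors with
$M_I(\Delta'(a_i-a_{i'})\cdot\alpha)\leq\eta$ for $i\neq i'$. For suitable
$\zeta_i$ of modulus one, Cauchy--Schwarz gives
\[
 4\eta K^2n\leq\sum_{j\in I}\Bigl|\sum_i\zeta_i\,e(\Delta'q^ja_i\cdot\alpha)\Bigr|^2
 \leq(K+\eta K^2)\,\#I .
\]
Since $n\geq\#I/2$, we get $K\leq1/\eta$. Taking a maximal family, we see that only
$O(e^{\sqrt\ell})$ vectors $a$ have $m(a)>2\sqrt\eta$.

Suppose that $m(a)\leq\mu$, where $\mu\in(0,1)$ is fixed, and put
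$z_j=e(\Delta'q^ja\cdot\alpha)$. Then $\binom nk\E\,e([S]\,a\cdot\alpha)$ is the
coefficient of $\zeta^k$ in $\prod_{j\in A}(1+\zeta z_j)$. On the circle
$|\zeta|=k/(\mu n)$, the inequality of the means gives
\[
 \prod_{j\in A}|1+\zeta z_j|\leq(1+2\mu|\zeta|+|\zeta|^2)^{n/2}
 \leq\exp\Bigl(k+\frac{k^2}{2\mu^2n}\Bigr).
\]
By Cauchy's estimate, the bound $\binom nk\geq(n-k)^k/k!$ and Stirling's formula,
\[
 |\E\,e([S]\,a\cdot\alpha)|\ll\sqrt k\,\mu^k\Bigl(1-\frac kn\Bigr)^{-k}
 \exp\Bigl(\frac{k^2}{2\mu^2n}\Bigr)\ll\mu^{k/2},
\]
provided that $k/n\leq4\lambda/R$ is small in terms of $\mu$. Hence
\[
 \sum_{|a|<H}|\E\,e([S]\,a\cdot\alpha)|
 \ll1+e^{\sqrt\ell}(1-c_0/2)^{k/2}+H^3(2\sqrt\eta)^{k/2}.
\]
We have $k\geq\lambda\varepsilon\ell/(4R)$. By~\eqref{Hsize} the right side is $O(1)$
when $\eta$ is small in terms of $C$ alone. Now apply~\eqref{fejer}.
\end{proof}

It is essential in what follows that Lemma~\ref{hash} holds for \emph{every} large
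subset $A$ of $I$.

\begin{prop}\label{removal}
Let $\alpha_1,\dots,\alpha_R\in\R^d$ be regular. There is a positive measure $\nu$ on
families of integers $(U_\omega)_{\omega\in\{0,1\}^R}$, depending only on the background,
on $H$ and on the $\alpha_r$, with the following properties.
\begin{enumerate}
\item[(i)] For each $\omega$, the law of $U_\omega$ under $\nu$ is at most a constant
times the law of $U$. In particular $\nu$ has mass $O(1)$.
\item[(ii)] Let $\Psi,\psi_1,\dots,\psi_R$ be functions of $U$ bounded by $1$. Suppose
that $|\psi_r(U)-\psi_r(U')|\leq\zeta$ whenever $\|(U-U')\alpha_r\|\leq1/H$. Then
\[
 |\E\,\Psi\psi_1\cdots\psi_R|^{2^R}\ll
 \zeta+\int\prod_\omega\cC^{|\omega|}\Psi(U_\omega)\,d\nu,
\]
and the integral is real and nonnegative.
\item[(iii)] Let $P$ be a real quadratic polynomial whose leading coefficient $\beta$
satisfies
\begin{equation}\label{minor}
 \|j\beta\|\geq q^{-8\ell}\qquad(1\leq j\leq q^{5\ell}).
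\end{equation}
Let $f_Y(\tau)=\Phi(\tau,\xi_1Y,\dots,\xi_MY)$, where the $\xi_i$ are real and $\Phi$
is a trigonometric polynomial with $|\Phi|\leq1$ and of degree at most
$K\leq q^{\ell/2}$ in each variable. Put $V=X_{[\ell,10\ell)}$, $Y=U+V$ and
$Y_\omega=U_\omega+V$. Then
\[
 \int\Bigl|\E_V\prod_\omega\cC^{|\omega|}f_{Y_\omega}(P(Y_\omega))\Bigr|\,d\nu
 \ll\E\,\|f_Y\|_{U^R}+(2K)^{O_{R,M}(1)}e^{-c\ell}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Divide $\T^d$ into $H^d$ cubes of side $1/H$, and let $B_r(S)$ be the cube containing
$[S]\alpha_r$. Let $\nu_0$ be the law of $(S_1^0,\dots,S_R^0)=(S_1,\dots,S_R)$. We pass
from $\nu_{r-1}$ to $\nu_r$ by adjoining one more set. Let $A_r$ be the complement in
$I$ of the sets $S_s^0$ $(s\neq r)$ and $S_s^1$ $(s<r)$. Choose $S_r^1$ uniformly
among the subsets of $A_r$ of size $k_r$, and multiply by the weight
\[
 H^d\,\mathbf 1\bigl[B_r(S_r^1)=B_r(S_r^0)\bigr].
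\]
Finally put $\nu=\nu_R$ and $U_\omega=U_*+\sum_r[S_r^{\omega_r}]$. We record three
facts.

First, $\#A_r\geq(1-4\lambda)\#I$. By Lemma~\ref{hash}, integrating over $S_r^1$ with
all earlier sets fixed gives a factor $O(1)$.

Second, in this integration a single value of $S_r^1$ has mass at most
\begin{equation}\label{atoms}
 H^3\binom{\#A_r}{k_r}^{-1}\leq H^3R^{-k_r}\leq e^{-k_r},
\end{equation}
by~\eqref{Hsize} and because $R$ is large.

Third, without its weights $\nu_{r-1}$ is invariant under permutations of $I$, and the
weights do not involve $S_r^0$. Also $S_r^0\subseteq A_r$. So, given all the other sets,
$S_r^0$ is uniform among the subsets of $A_r$ of size $k_r$. Hence $\nu_r$ is symmetric
in $S_r^0$ and $S_r^1$, and the later steps preserve this symmetry.

The first fact gives (i) for $\omega=\mathbf 0$, and the symmetry gives it for all
$\omega$.

For (ii) we may assume, at a cost $O(\zeta)$, that $\psi_r$ is a function of
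$(S_1,\dots,S_R)$ that depends on $S_r$ only through $B_r(S_r)$. Let $\Pi_r$ be the
product over $\omega\in\{0,1\}^r$ of $\cC^{|\omega|}(\Psi\psi_{r+1}\cdots\psi_R)$,
evaluated at $(S_1^{\omega_1},\dots,S_r^{\omega_r},S_{r+1}^0,\dots,S_R^0)$. Let $\Pi'$
be $\Pi_{r-1}$ without its factors $\psi_r$. These factors depend on $S_r^0$ only
through $B_r(S_r^0)$. By Cauchy--Schwarz and the third fact,
\[
 \Bigl|\int\Pi_{r-1}\,d\nu_{r-1}\Bigr|^2
 \ll\int H^d\sum_B\Bigl|\E_{S_r^0\subseteq A_r}\mathbf 1[B_r(S_r^0)=B]\,\Pi'\Bigr|^2
 d\nu_{r-1}
 =\int\Pi_r\,d\nu_r .
\]
Using this for $r=1,\dots,R$ proves (ii).

For (iii) put $e_r=[S_r^1]-[S_r^0]$ and $u_r=2\beta e_rV$. Then
\[
 P(Y_\omega)=P(Y_{\mathbf 0})+\omega\cdot u+P(U_\omega)-P(U_{\mathbf 0}).
\]
For a fixed family $(U_\omega)$, the product in (iii) is thus a trigonometric
polynomial in $P(Y_{\mathbf 0})$, $\xi_1V,\dots,\xi_MV$ and $u$. It has degree $O(K)$
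and is bounded by $1$. The terms not involving $u$ sum to its mean over $u\in\T^R$.
By~\eqref{gcs} this mean is at most $\|f_{Y_\omega}\|_{U^R}$ in modulus, with
$\omega=(1,\dots,1)$. By (i) these terms contribute $O(\E\|f_Y\|_{U^R})$.

Each other term is bounded by
\[
 \Bigl|\E_V\,e\Bigl(a_0\beta V^2+\Bigl(\xi+2\beta\sum_ra_re_r\Bigr)V\Bigr)\Bigr|,
\]
where the $a_i$ are integers of size $O(K)$, $(a_1,\dots,a_R)\neq0$, and $\xi$ depends
on the family only through $U_{\mathbf 0}$. We show that the integral of this is
$O(e^{-c\ell})$. Write $V=q^\ell V_1+q^{2\ell}V_2$, with $V_1$ and $V_2$ distributed as
$X_\ell$ and $X_{8\ell}$. If $a_0\neq0$, then by~\eqref{box} the fourth power of the
term is at most $\E|\varphi_{8\ell}(2a_0\beta q^{3\ell}(V_1-V_1'))|^2$, and
Lemma~\ref{linear} applies by~\eqref{minor}. If $a_0=0$, the term is at most
$|\varphi_{8\ell}(q^{2\ell}(\xi+2\beta\sum_ra_re_r))|$. Take the largest $r$ with
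$a_r\neq0$, integrate out the sets adjoined after $S_r^1$, and fix those before it.
By~\eqref{minor} and~\eqref{atoms}, Lemma~\ref{linear} applies to $m=[S_r^1]$.
\end{proof}

\section{Proof of Theorems~\ref{missing} and~\ref{random}}\label{sec:main}

Both theorems follow from a version in which the leading digits are fixed.

\begin{prop}\label{prefix}
Let $h\in\{2,3,4\}$. There are $\gamma\in(0,1)$ and $c>0$ with the following property.
Let $g=\lfloor\gamma L\rfloor$, and let $n_0$ be a multiple of $q^{L-g}$ with
$q^{L-1}\leq n_0<q^L$. Then for all $\theta$ and all digital weights $\chi$,
\[
 \mathcal S:=\bigl|\E\,\chi\,e\bigl(\theta s_q(p(n_0+X_{L-g}))\bigr)\bigr|
 \ll\exp\bigl(-c\|(q-1)\theta\|^2L\bigr).
\]
\end{prop}

\begin{proof}
We choose constants $\gamma,\gamma_1,K_1,\gamma_2,K_2,\gamma_3$ in this order. Each
$\gamma$ is sufficiently small, and each $K$ is a sufficiently large integer, in terms
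of the constants before it. Let $L$ be large and put
\begin{gather*}
 t=5g,\qquad \ell_i=\lfloor\gamma_iL\rfloor,\qquad w_i=\lceil L/K_i\rceil\quad(i=1,2),\\
 w=\lfloor\gamma_3L\rfloor,\qquad b=L-g-10\ell_1 .
\end{gather*}
Thus each of $g,\ell_1,w_1,\ell_2,w_2,w$ is a small fraction of the one before. Put
$R_1=1$ if $h=3$ and $R_1=2K_1$ if $h=4$. In both cases put $R_2=2^{R_1+1}K_2$ and
$R=R_1+R_2$. If $h=2$, put $R=1$. With $c_R$ from Lemma~\ref{gowers}, let
\[
 \rho=\Bigl\lfloor\frac{c_R\|(q-1)\theta\|^2w}{2\log q}\Bigr\rfloor\leq\frac w2 .
\]
This is the only parameter that depends on $\theta$.

For bounded nonnegative quantities we write $A\preceq B$ if $A\ll(B+q^{-\rho})^c$ for
some constant $c>0$. This relation is transitive, and it absorbs errors of size
$O(e^{-cL})$, which we call negligible. By H\"older's inequality,
$\int f\preceq\int f^k$ for fixed $k$, if $0\leq f\leq1$ and the measure has mass
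$O(1)$. We have to show that $\mathcal S\preceq0$.

Write $n=n_0+X_{L-g}=x+y+z$, where
\[
 x=X_{10\ell_2},\qquad y=q^bY=X_{[b,\,b+10\ell_1)},\qquad z=n_0+X_{[10\ell_2,\,b)} .
\]
Let $f$ be a real polynomial of degree $d\in\{2,3,4\}$ whose leading coefficient has
modulus between $q^{-db+g}$ and $q^{-g}$. Lemma~\ref{weyl} with $M=g/2$
and~\eqref{fejer} give
\begin{equation}\label{spread}
 \Prob\bigl(f(z)\text{ lies in a given arc of length }q^{-k}\bigr)\ll q^{-k}
 \qquad(0\leq k\leq8\ell_1).
\end{equation}

We single out the positions in the \emph{zones} $Z_i=[iL-t,iL+t)$, $1\leq i<h$. Put
\[
 J=b+11\ell_2\quad(h=2),\qquad J=(h-2)L+6\ell_2\quad(h=3,4).
\]
The interval $[J-w,J)$ lies in one zone, say $Z_{i_0}$. Call $n$ \emph{clean} if
$\|p(n)/q^J\|\geq q^{-\rho}$ and $\|p(n)/q^j\|\geq q^{-w}$ for all
$L/2\leq j\leq(h-1/2)L$. By~\eqref{spread}, $n$ is clean except with probability
$O(q^{-\rho})$.

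\medskip
\textit{Step 1: removing the zones.} Write $p(x+y+z)=\sum_{r,s}p_{r,s}(z)x^ry^s$. The
\emph{signature} $\sigma(z)=(\sigma_1,\sigma_2)$ consists of the following data.
\begin{itemize}
\item $\sigma_1$ lists the digits of $p(z)$ in the intervals $[iL-2t,iL+t)$,
$1\leq i<h$, except those in $\Omega=[J-w,J-\rho)$.
\item $\sigma_2$ lists the first $4t$ digits after the point of
$p_{r,s}(z)q^{sb}/q^{iL+t}$, for $1\leq i<h$ and $(r,s)\neq(0,0)$.
\end{itemize}
Let $\Gamma(z)$ be the integer formed by the digits of $p(z)$ in $\Omega$. We claim that
there are numbers $\pi(\sigma)>0$ with sum $1$ such that for all $\sigma$ and $\Gamma$,
\begin{equation}\label{sign}
 \Prob\bigl(\sigma(z)=\sigma,\ \Gamma(z)=\Gamma\bigr)\ll q^{\rho-w}\pi(\sigma).
\end{equation}

Prescribing $\sigma_2$ confines $O(1)$ integer polynomials in $z$, of degree less than
$h$, to intervals modulo powers of $q$. By finite Fourier expansion, the indicator of
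this event is a linear combination of functions $e(f(z))$ with $\deg f<h$, and the sum
of the moduli of the coefficients is $L^{O(1)}$. Prescribing $\sigma_1$ and $\Gamma$
confines $(p(z)/q^{iL+t})_i$ to a cube of side $q^{-3t}$. For a nonzero integer vector
$a$ with $|a|<q^{3t}$ we have
\[
 q^{-(h-1)L-t}\leq\Bigl|\sum_ia_iq^{-iL-t}\Bigr|\ll q^{-L+2t},
\]
so Lemma~\ref{weyl} applies with $d=h$ and $M=L/2$. By~\eqref{fejer}, the probability
in~\eqref{sign} is
\[
 \ll q^{-3t(h-1)}\bigl(\Prob(\sigma_2)+q^{O(t)}e^{-cL}\bigr),
\]
with $c$ independent of $\gamma$. There are $q^{O(t)}$ possible lists $\sigma_2$ and
$q^{3t(h-1)+\rho-w}$ possible lists $\sigma_1$. This proves~\eqref{sign} for small
$\gamma$.

Let $z'$ be an independent copy of $z$, and put
\[
 n'=x+y+z',\qquad W=\frac{\mathbf 1[\sigma(z)=\sigma(z')]}{\pi(\sigma(z))},
 \qquad D=\Gamma(z')-\Gamma(z).
\]
By~\eqref{sign}, for every integer $D_0$,
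\begin{equation}\label{W}
 \E_{z'}W\ll1,\qquad \E_zW\ll1,\qquad \E_{z,z'}\,W\,\mathbf 1[D=D_0]\ll q^{\rho-w}.
\end{equation}
For fixed $x$ and $y$, split the average over $z$ according to $\sigma(z)$ and apply
Cauchy--Schwarz with the weights $\pi(\sigma)$. Since $\chi$ is a function of $z$ times
a function of $(x,y)$, we obtain
\[
 \mathcal S^2\leq\E_{z,z'}\,W\,\bigl|\E_{x,y}\,e\bigl(\theta s_q(p(n))-\theta s_q(p(n'))\bigr)\bigr|.
\]
If $\sigma(z)=\sigma(z')$, then, since $x^rY^s\leq q^t$,
\[
 p(n')\equiv p(n)+\mathbf 1[i=i_0]\,Dq^{J-w}+O(q^{iL-2t})\pmod{q^{iL+t}} .
\]
Suppose that $n$ is clean. Then the error term does not affect the digits in $Z_i$,
and adding $Dq^{J-w}$ affects only the digits in $[J-w,J)$, because $|D|<q^{w-\rho}$.
So the digits in all the zones together contribute exactly the factor
$F_D(p(n)/q^J)$, with $F_D$ as in~\eqref{FD}.

Let $F$ be the Fej\'er mean of $F_D$ of degree $q^{3w}$. Then $|F|\leq1$, the Lipschitz
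constant of $F$ is $O(q^{3w})$, and $\|F\|_{U^R}\leq\|F_D\|_{U^R}$. For clean $n$, the
point $p(n)/q^J$ is at distance at least $q^{-2w}$ from the jumps of $F_D$, so there
$F-F_D\ll q^{-w}$.

For clean $n$, the digits of $p(n)$ outside the zones contribute a product
$G=G_{\rm low}G_1G_2G_{\rm high}$, whose factors are as follows.
\begin{itemize}
\item $G_{\rm low}$ comes from the positions below $L-t$. It does not depend on $y$.
\item $G_{\rm high}$ comes from the positions from $(h-1)L+t$ on. We compute it from
$p(y+z)$, which has the same digits there. So it does not depend on $x$.
\item $G_1$ comes from $[L+t,2L-t)$ if $h=4$, and is $1$ otherwise.
\item $G_2$ comes from $[(h-2)L+t,(h-1)L-t)$ if $h\geq3$, and is $1$ otherwise.
\end{itemize}
Cut the interval of $G_i$ into $K_i$ blocks $[j',j)$ of length at most $w_i$. A block
contributes a step function of $p(n)/q^j\in\T$. Without changing its value at clean
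$n$, we replace this step function by a function bounded by $1$ with Lipschitz constant
$O(q^{2w_i})$. With these conventions $G(n)$ is defined for all $n$. By~\eqref{W}, the
cases in which $n$ or $n'$ is not clean cost $O(q^{-\rho})$. Therefore
\begin{equation}\label{step1}
 \mathcal S\preceq\E_{z,z'}\,W\,\bigl|\E_{x,y}\,F(p(n)/q^J)\,G(n)\,\overline{G(n')}\bigr|.
\end{equation}

We shall deduce that
\begin{equation}\label{goal}
 \mathcal S\preceq\E_{z,z'}\,W\,\|F\|_{U^R}^{2^R}.
\end{equation}
This suffices. Indeed, by~\eqref{W} and Lemma~\ref{gowers}, the right side is
\[
 \ll q^\rho\exp\bigl(-c_R\|(q-1)\theta\|^2w\bigr)\leq q^{-\rho}.
\]

\medskip
\textit{Step 2: the case $h=2$.} Here $G(n)\overline{G(n')}$ is a function of $x$ times
a function of $y$. Expand $F$ in its Fourier series. In the term with frequency
$a\neq0$, the coefficient of $xY$ in the phase is $\beta=a\,p''(0)\,q^{-11\ell_2}$.
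By~\eqref{box}, the fourth power of the modulus of its average is at most
$\E|\varphi_{11\ell_2}(\beta(x-x'))|^2$. By Lemma~\ref{linear} this is
$O(e^{-c\ell_2})$. There are $O(q^{3w})$ such terms, so their sum is negligible. The
term $a=0$ is at most $\|F\|_{U^1}$, and~\eqref{goal} follows. From now on $h\geq3$.

\medskip
\textit{Step 3: differencing in $y$.} We construct a positive measure $\mu$ on tuples
$(z,z',(y_\omega))$, $\omega\in\{0,1\}^{R_1}$, with two properties. First, under $\mu$
the law of each $(z,y_\omega)$ and of each $(z',y_\omega)$ is at most a constant times
the law of $(z,y)$. Second, with $n_\omega=x+y_\omega+z$ and $n'_\omega=x+y_\omega+z'$,
\begin{equation}\label{step3}
 \mathcal S\preceq\int\Bigl|\E_x\prod_\omega\cC^{|\omega|}
 \Bigl(F(p(n_\omega)/q^J)\,G_2(n_\omega)\,\overline{G_2(n'_\omega)}\Bigr)\Bigr|\,d\mu .
\end{equation}

If $h=3$, let $y_0$ and $y_1$ be independent copies of $y$, and give $(z,z')$ the
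weight $W$. One application of Cauchy--Schwarz to the average over $y$
in~\eqref{step1} removes $G_{\rm low}$. The factors $G_{\rm high}$ do not depend on $x$,
so we get~\eqref{step3}.

Let $h=4$, and consider a block $[j',j)$ of $G_1(n)$. We have $t\leq j-b\leq b$, and so,
modulo $1$,
\[
 \frac{p(n)}{q^j}=\frac{p(x+z)}{q^j}+Y\,\alpha\cdot(1,x,x^2)+O(q^{-g}),\quad
 \alpha=q^{b-j}\Bigl(p'(z),\,p''(z),\,\frac{p'''(z)}2\Bigr).
\]
Together with the blocks of $G_1(n')$ this gives $R_1$ vectors $\alpha$. They do not
depend on $x$ or $y$. Write $Y=U+V$ as in Proposition~\ref{removal}, with $\ell=\ell_1$,
with $R_1$ colours and with $H=q^{4w_1}$. Then~\eqref{Hsize} holds with
$C=9/\gamma_1$, so $\eta$ does not depend on $K_1$.

We check that $\alpha$ is regular except with negligible probability. Fix a typical
background and let $0<|a|\leq2H$. If $(a_1,a_2)\neq0$, then $\Delta'a\cdot\alpha$ is a
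polynomial in $z$ of degree $2$ or $3$ to which~\eqref{spread} applies, and we use
Lemma~\ref{conc}(i). Otherwise we use Lemma~\ref{conc}(ii) with $k=j-b$. There the bound
$(1-2c_0)^{v}+\eta/2$ is always at most $1-c_0$, and it exceeds $\eta$ for only
$\ell_1^{O(1)}$ values of $a_3$. Hence $\alpha$ is regular except with probability
$O(H^3e^{-c\eta^2\ell_1})$, which is negligible for large $K_1$. By~\eqref{W} we may
discard all cases in which the background is not typical or one of the $R_1$ vectors is
not regular.

In the remaining cases let $\nu$ be the measure of Proposition~\ref{removal}. For fixed
$x$ and $V$, apply part (ii). The $\psi_r$ are the factors of
$G_1(n)\overline{G_1(n')}$, the factors $G_{\rm low}$ are constant, and $\Psi$ is the
product of all other factors. Since $x^2\leq q^{w_1}$, we can take $\zeta\ll q^{-w_1}$.
Now average over $x$ and $V$, on which $\nu$ does not depend. This
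gives~\eqref{step3}, where $y_\omega=q^b(U_\omega+V)$ and $\mu$ is obtained by averaging
$W\nu$ over $z$, $z'$, the background and $V$. The first property of $\mu$ follows
from~\eqref{W} and part (i).

\medskip
\textit{Step 4: differencing in $x$.} The functions $G_2$ in~\eqref{step3} have $R_2$
factors in all. Each is a function of
\[
 \frac{p(m+x)}{q^j}=\frac{p(m)}{q^j}+\alpha x+O(q^{-g}),\qquad \alpha=\frac{p'(m)}{q^j},
\]
where $m$ is one of $z+y_\omega$, $z'+y_\omega$ and $(h-2)L+t\leq j\leq(h-1)L-t$. Write
$x=U+V$ as in Proposition~\ref{removal}, now with $\ell=\ell_2$, with $R_2$ colours and
with $H=q^{4w_2}$. Then~\eqref{Hsize} holds with $C=2^{R_1+4}/\gamma_2$, which does not
depend on $K_2$. For fixed $y$ and $0<|a|\leq2H$, the estimate~\eqref{spread} applies to
$\Delta'a\,p'(z+y)/q^j$, since $t\geq(h-1)(L-b)+g$. By Lemma~\ref{conc}(i) and the first
property of $\mu$, all $R_2$ numbers $\alpha$ are regular outside a negligible set, once
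$K_2$ is large.

It remains to describe the factors $F$. Put $m_\omega=z+y_\omega$, and let $P(x)$ be the
Taylor polynomial of degree two of $p(m_{\mathbf 0}+x)/q^J$. Since
$m_{\mathbf 0}\asymp q^L$, its leading coefficient is $\asymp q^{-6\ell_2}$, and
so~\eqref{minor} holds. Since $|m_\omega-m_{\mathbf 0}|<q^{L-g}$, we have
$(p''(m_\omega)-p''(m_{\mathbf 0}))/q^J\ll q^{-g}$. Hence there are real $\xi_\omega$ and
$\xi'_\omega$, independent of $x$, with
\[
 p(n_\omega)/q^J=P(x)+\xi_\omega x+\xi'_\omega+O(q^{-g/2}).
\]
Up to a negligible error, the product of the factors $F$ in~\eqref{step3} is therefore
$f_x(P(x))$, where
\[
 f_x(\tau)=\prod_\omega\cC^{|\omega|}F(\tau+\xi_\omega x+\xi'_\omega).
\]
Apply Proposition~\ref{removal}(ii) for each $V$, with $\zeta\ll q^{-w_2}$, then average
over $V$ and apply part (iii). The degree $K$ there is $O(q^{3w})$, so the error term is
negligible for small $\gamma_3$. We obtain
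$\mathcal S\preceq\int\E_x\|f_x\|_{U^{R_2}}\,d\mu$. Raise the norm to the power
$2^{R_2}$, write it out, and translate $\tau$ by $P(x)$. This gives
\begin{equation}\label{step4}
 \mathcal S\preceq\int_{\T^{R_2}}\int_\T\int\E_x\prod_{\omega\in\{0,1\}^{R_1}}
 \cC^{|\omega|}\,\partial_uF\Bigl(\tau+\frac{p(n_\omega)}{q^J}\Bigr)\,d\mu\,d\tau\,du .
\end{equation}

\medskip
\textit{Step 5: the average over $y$.} Let $h=4$. Since $3b>J$, the number
$p(x+y+z)/q^J$ is, modulo $1$, a quadratic polynomial in $Y$ with leading coefficient
$\beta=p''(x+z)q^{2b-J}/2$. We have $2g\leq J-2b\leq3g$, so~\eqref{spread} applies to
$j\beta$ for $1\leq j\leq q^{5\ell_1}$. Hence~\eqref{minor} holds with $\ell=\ell_1$,
except with probability $O(q^{-3\ell_1})$. Fix $z,z',x,\tau,u$ and the background, and
apply Proposition~\ref{removal}(iii) to the measure $\nu$ of Step~3, with $M=0$ and
$\Phi=\partial_uF(\tau+\cdot)$. We get
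\[
 \mathcal S\preceq\E_{z,z'}\,W\int\|\partial_uF\|_{U^{R_1}}\,du
 \preceq\E_{z,z'}\,W\int\|\partial_uF\|_{U^{R_1}}^{2^{R_1}}\,du .
\]
The last integral equals $\|F\|_{U^R}^{2^R}$, which proves~\eqref{goal}.

Let $h=3$. By Parseval's identity in $\tau$, the right side of~\eqref{step4} is
\[
 \E_{z,z'}\,W\int\sum_{a\ll q^{3w}}\bigl|\widehat{\partial_uF}(a)\bigr|^2\,
 \E_x\bigl|\E_y\,e(a\,p(n)/q^J)\bigr|^2\,du .
\]
The term $a=0$ is the right side of~\eqref{goal}. For $a\neq0$ we bound the Fourier
coefficient by $1$, remove $W$ by~\eqref{W}, and expand the square. The case $y_0=y_1$
has probability $O(e^{-c\ell_1})$. Otherwise $a(p(x+y_0+z)-p(x+y_1+z))/q^J$ is quadratic
in $z$, and its leading coefficient has modulus between $q^{-2g}$ and $q^{-g}$. By
Lemma~\ref{weyl} the average over $z$ is $O(e^{-cg})$. So the terms $a\neq0$ are
negligible in total, and~\eqref{goal} holds.
\end{proof}

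\begin{proof}[Proof of Theorem~\ref{random}]
With probability $1-O(e^{-cL})$ the integer $X_L$ has $L'\geq L/2$ digits. Condition on
$L'$ and on the leading $\lfloor\gamma L'\rfloor$ digits, and apply
Proposition~\ref{prefix}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{missing}]
Let the digits be uniform on $\cD$, and let $N$ have $L$ digits. Then
$\#\cK(N)\asymp(\#\cD)^L$ for large $N$. The elements with fewer than $L/2$ digits form
a proportion $O(N^{-c})$. Group the integers with digits in $\cD$ by their length
$L'\geq L/2$ and their leading $\lfloor\gamma L'\rfloor$ digits. At most one group is
cut by the condition $n<N$, and it has $O(\#\cK(N)N^{-c})$ elements.
Proposition~\ref{prefix} applies to each complete group, which
proves~\eqref{eq:missing}.

To obtain~\eqref{eq:classes}, detect the congruence with $\theta=j/m$, $0\leq j<m$. By
\eqref{nines}, the multiples $j$ of $m/d$ give the main term. For all other $j$ we have
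$\|(q-1)j/m\|\geq1/m$.
\end{proof}

\section{Proof of Theorems~\ref{local} and~\ref{ratio}}\label{sec:local}

We combine Theorem~\ref{random} with the moment method of Bassily and
K\'atai~\cite{BK}, as is done for primes in~\cite{DMR09}.

\begin{proof}[Proof of Theorem~\ref{local}]
Choose $u>0$ such that the law on $\{0,\dots,q-1\}$ with masses proportional to
$1,u,\dots,u^{q-1}$ has mean $k/L$. Then $u$ lies in a compact subset of $(0,\infty)$
that depends only on $q$ and $\kappa$. Give the digits this law. The classical local
limit theorem shows that
\begin{equation}\label{slice}
 \Prob(s_q(X_L)=k)\gg L^{-1/2}.
\end{equation}
Conditionally on this event, $n=X_L$ is uniform on $\{n<q^L: s_q(n)=k\}$. Write $\E'$
for the conditional expectation. For every function $\Psi$, Fourier inversion gives
\begin{equation}\label{cond}
 |\E'\Psi(n)|\ll L^{1/2}\sup_\vartheta|\E\,\Psi(n)\,e(\vartheta s_q(n))| .
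\end{equation}
By~\eqref{nines} we have $s_q(p(n))\equiv m\bmod(q-1)$ whenever $s_q(n)=k$. The
proportion in the theorem is therefore
\begin{equation}\label{inv}
 (q-1)\int_{|\theta|\leq1/(2q-2)}\E'\,e\bigl(\theta(s_q(p(n))-m)\bigr)\,d\theta .
\end{equation}
Put $\theta_0=L^{-1/2}\log L$. By Theorem~\ref{random} and~\eqref{cond}, the range
$|\theta|>\theta_0$ contributes $O(L^{-1})$.

Put $M=\lceil L^{1/4}\rceil$, $\mathcal J=[2M,hL-2M)$ and $r_0=2\lceil\log^4L\rceil$. We
claim that any $r\leq r_0$ digits of $p(n)$, at distinct positions
$j_1,\dots,j_r\in\mathcal J$, take prescribed values with conditional probability
\begin{equation}\label{indep}
 q^{-r}+O\bigl(\exp(-L^{1/5})\bigr).
\end{equation}
The digit at $j_i$ is detected by the indicator of an arc of length $1/q$, evaluated at
$p(n)/q^{j_i+1}$. Replace each indicator by its Fej\'er mean of degree $H^2$, where
$H=\lceil\exp(2L^{1/5})\rceil$. The error is $O(1/H)$, except within distance $1/H$ of
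the endpoints. By~\eqref{fejer}, \eqref{cond} and Lemma~\ref{weyl}, the exception has
conditional probability $O(1/H)$.

The Fourier coefficients of these means vanish at the nonzero multiples of $q$, and the
sum of their moduli is $O(\log H)$. In the expanded product, the zero frequency vector
gives $q^{-r}$. Every other vector $(a_i)$ that occurs has
$\alpha=\sum_ia_iq^{-j_i-1}\neq0$, as one sees from the largest $j_i$ with $a_i\neq0$.
Hence $q^{-hL+2M}\leq|\alpha|\leq rH^2q^{-2M}$. By Lemma~\ref{weyl} and~\eqref{cond},
these vectors contribute $L^{O(r)}e^{-cM}$ in total. This proves~\eqref{indep}.

Let $\Sigma$ be the sum of the digits of $p(n)$ in $\mathcal J$, minus
$\mu_q\#\mathcal J$. Let $\Sigma^*$ be the same expression for independent uniform
digits. By~\eqref{indep}, their moments of order at most $r_0$ differ by
$O(\exp(-L^{1/6}))$. Also $\E(\Sigma^*)^{r_0}\leq(Cr_0L)^{r_0/2}$ for a constant $C$.
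Taylor's formula of order $r_0$ now gives
\[
 \E'\,e(\theta\Sigma)=\E\,e(\theta\Sigma^*)+O(L^{-1})\qquad(|\theta|\leq\theta_0).
\]
Since $s_q(p(n))=h\mu_qL+\Sigma+O(M)$, it follows that in the same range
\[
 \E'\,e\bigl(\theta(s_q(p(n))-h\mu_qL)\bigr)
 =\exp(-2\pi^2\theta^2h\sigma_q^2L)+O(L^{-1/4}\log L).
\]
We insert this into~\eqref{inv} and extend the Gaussian integral to $\R$. The total
error is $O(L^{-3/4}\log^2L)$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ratio}]
If $n$ solves~\eqref{eq:ratio}, then $k=s_q(n)$ satisfies the stated conditions,
by~\eqref{nines}. Conversely, these conditions are periodic in $k$. So, with
$L=\lfloor\log_qN\rfloor$, we can satisfy them with $k=h\mu_qL/r+O(1)$. As $r>h/2$, we
have $0<h\mu_q/r<q-1$. With $u$ as in~\eqref{slice}, the number of $n<q^L$ with
$s_q(n)=k$ is
\[
 (1+u+\dots+u^{q-1})^L\,u^{-k}\,\Prob(s_q(X_L)=k)\gg q^{\beta_rL}L^{-1/2}.
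\]
By Theorem~\ref{local} with $m=rk=h\mu_qL+O(1)$, a proportion $\gg L^{-1/2}$ of them
solve~\eqref{eq:ratio}.
\end{proof}

\end{document}
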